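\documentclass{amsart}
\usepackage{amsmath, amssymb, enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title{A Grayson theorem for the harmonic mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider closed connected hypersurfaces embedded in $\R^{n+1}$, $n\ge 2$, with no assumption on their curvature, shape or topology. We prove that their level set flow by harmonic mean curvature never disconnects. We also prove that for almost every leaf of any foliation by such hypersurfaces, the flow becomes smooth and uniformly convex before its extinction time and shrinks to a round point.
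\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with closed hypersurfaces in $\R^{n+1}$, $n\ge2$, which move by the {\em harmonic mean curvature flow}
\begin{equation}\label{HMCF}
\frac{\partial X}{\partial t}=-\kappa\,\nu,\qquad \kappa=\frac{S_n}{S_{n-1}}. \tag{HMCF}
\end{equation}
Here $\nu$ is the outer unit normal and $S_m$ is the $m$-th elementary symmetric function of the principal curvatures $\lambda_i$. On a strictly convex hypersurface $\kappa=(\sum\lambda_i^{-1})^{-1}$, and for surfaces in $\R^3$ the speed is the quotient $G/H$ of the Gauss and mean curvatures. The equation is weakly parabolic while the second fundamental form lies in the cone
$$\Gamma=\{S_1>0,\dots,S_{n-1}>0\},$$
which for $n=2$ means $H>0$. It degenerates where $\kappa=0$. In particular the cylinder $S^{n-1}\times\R$ does not move.

Andrews \cite{An1} proved that a smooth uniformly convex hypersurface shrinks to a {\em round point}: it stays smooth and uniformly convex, contracts to a point, and converges smoothly to a sphere after rescaling. Weakly convex initial data were treated by Dieter \cite{Di}, Caputo and Daskalopoulos \cite{CD}, and Caputo, Daskalopoulos and Sesum \cite{CDS}. Daskalopoulos and Hamilton \cite{DH} studied negatively curved surfaces of revolution with boundary.

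Closed nonconvex surfaces were taken up by Daskalopoulos and Sesum \cite{DS}. They proved short time existence when $H>0$. For star-shaped surfaces they continued the flow up to extinction, assuming that $H$ stays bounded away from zero along a regularization. For star-shaped mean convex surfaces of revolution they removed this assumption and obtained convergence to a round point.

The model for such results is the theorem of Gage--Hamilton \cite{GH} and Grayson \cite{Gr}, that every embedded closed plane curve shrinks to a round point under curve shortening. In higher dimensions the mean curvature flow pinches necks, and round points are known for special classes of nonconvex data, as in \cite{MP}. Necks also pinch under the fully nonlinear flow of \cite{BH}. The results of \cite{DS} suggest that \eqref{HMCF} might behave like curve shortening instead. We will show that it does, in every dimension, for generic initial data of any shape and topology.

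Such a theorem has to be about weak solutions. Indeed, along a classical solution in $\R^3$ the area decreases at the rate $2\pi\chi$. Take a mean convex sphere of area $a>4\pi$ inside the unit ball, for instance a thin tube around a long coiled arc. At time $t$ it has area $a-4\pi t$ and lies in a ball whose boundary has area $4\pi(1-t)$. Hence it cannot become convex while it is a classical solution.

\medskip

We define the weak flow as follows. The formula $\kappa=S_n/S_{n-1}$ and the cone $\Gamma$ make sense for symmetric $(n+1)\times(n+1)$ matrices, and we use them in this sense from now on. An $n\times n$ matrix is completed by a zero row and column, which does not change $\kappa$. Since $\kappa$ is concave, it is an infimum of linear functions. Let $\mathcal B$ be the set of symmetric $B$ with $\tr(BA)\ge\kappa(A)$ for all $A\in\Gamma$, and put
$$\kappa_k(A)=\min\{\tr(BA):\ B\in\mathcal B,\ k^{-1}I\le B\le kI\},\qquad k\ge2 .$$
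These speeds are defined for all $A$. They decrease to $\kappa$ on $\Gamma$ and to $-\infty$ outside $\overline\Gamma$. Given a compact set $K$, let $u_0$ be continuous and constant outside a ball, with $K=\{u_0\le0\}$. By \cite{CGG} there is a unique viscosity solution $u_k$, with initial value $u_0$, of the level set equation
\begin{equation}\label{eq-level}
\partial_tu_k=\kappa_k(\Pi\,D^2u_k\,\Pi),\qquad \Pi=I-\frac{Du_k\otimes Du_k}{|Du_k|^2}.
\end{equation}
By comparison, $u_k$ decreases with $k$. The {\em weak flow} of $K$ is
$$K_t=\{u(\cdot,t)\le0\},\qquad u=\inf_k u_k .$$
Since $K_t=\bigcap_{\delta>0}\bigcup_k\{u_k(\cdot,t)<\delta\}$, it depends only on $K$. It agrees with an embedded classical solution for as long as the latter exists with curvature in $\Gamma$ (Theorem \ref{thm-weak}).

\begin{thm}\label{thm-main}
Let $n\ge2$. Let $K^\sigma\subset\R^{n+1}$, with $\sigma$ in an open interval, be increasing compact domains whose boundaries are connected smooth hypersurfaces forming a smooth foliation. Let $K^\sigma_t$ be the weak flow of $K^\sigma$ and $T(\sigma)<\infty$ its extinction time.
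\begin{enumerate}[(i)]
\item For every $\sigma$, the set $K^\sigma_t$ is connected for all $0\le t\le T(\sigma)$.
\item For almost every $\sigma$ there is $t_*<T(\sigma)$ such that, on $[t_*,T(\sigma))$, the boundary $\partial K^\sigma_t$ is a smooth uniformly convex solution of \eqref{HMCF}. It shrinks to a round point as $t\to T(\sigma)$.
\end{enumerate}
\end{thm}

Thus, given any closed connected embedded hypersurface, almost every nearby parallel hypersurface flows to a single round point. This applies in particular to mean convex surfaces of any genus in $\R^3$. We do not know whether the exceptional null set in (ii) can be nonempty, and we make no claim about smoothness before $t_*$. The only use of genericity is through the theorems of Lebesgue on monotone functions and on density points.

In \cite{DS}, following Smoczyk \cite{Sm}, the curvature is compared with a positive solution of the linearized equation, which is supplied by star-shapedness. Here such a solution is supplied by the foliation. Our non-collapsing estimate is a finite version of those of Andrews \cite{An2} and Andrews, Langford and McCoy \cite{ALM}. We also use the regularization by graphs of Evans and Spruck \cite{ES}, the ramps of Altschuler and Grayson \cite{AG}, and the small perturbation theory of Savin \cite{Sa} and Wang \cite{Wa}. Blowing up where a curvature ratio is nearly extremal is an idea of White \cite{Wh}. As we have no smooth limit, we combine it with the invariance theorem of Bony \cite{Bo}. Results for almost every member of a monotone family are familiar in free boundary problems \cite{FRS}.

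\begin{rem}\label{rem-facts}
We will use some standard facts about symmetric functions, see \cite[Section 2]{HS}.
\begin{itemize}
\item $\Gamma$ is an open convex cone containing the positive definite matrices, and $S_{n-1}=0$ on $\partial\Gamma$.
\item On $\Gamma$ the function $\kappa$ is concave, nondecreasing and homogeneous of degree one. Moreover $\kappa(A)\le\tr A$ and $\kappa\le C\,S_{n-1}^{1/(n-1)}$.
\item On $\Gamma_+=\{A\in\Gamma:\kappa(A)>0\}$ the derivative $\dot\kappa$ is positive definite. Every $A\in\Gamma_+$ has at least $n$ positive eigenvalues.
\end{itemize}
\end{rem}

The paper is organized as follows.
\begin{enumerate}[i.]
\item In section \ref{sec-weak} we establish the basic properties of the weak flow and approximate it by graphs in $\R^{n+2}$.
\item In section \ref{sec-noncollapse} we prove the non-collapsing estimate.
\item In section \ref{sec-conn} we move curves inside the evolving domain. This gives connectedness and, where $T$ is differentiable, a diameter bound at the parabolic scale.
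\item In section \ref{sec-limit} we pass to the limit at the extinction time and find round spheres in the level sets.
\item In section \ref{sec-convex} we trap the flow between convex solutions and show that the gap between them closes before extinction.
\end{enumerate}

\section{Existence of the weak flow}\label{sec-weak}

It suffices to prove Theorem \ref{thm-main} on compact subintervals. After relabeling we may therefore fix a smooth function $u_0\le2$, equal to $2$ outside a ball $B_R$, such that
$$K^\sigma=\{u_0\le\sigma\},\qquad \operatorname{int}K^\sigma=\{u_0<\sigma\},\qquad 0\le\sigma\le1 .$$
Then $K^\sigma_t=\{u(\cdot,t)\le\sigma\}$. We also put $\Omega^\sigma_t=\{u(\cdot,t)<\sigma\}$. The aim of this section is the following result.

\begin{thm}\label{thm-weak}
The functions $u_k$ converge to $u$ locally uniformly in $t>0$, and $|Du|\le C$, $|\partial_tu|\le C/t$. Moreover:
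\begin{enumerate}[(i)]
\item Let $D_t$, $t_0\le t\le t_1$, be compact domains bounded by a smooth solution of \eqref{HMCF} with curvature in $\Gamma$. Each of the inclusions $D_t\subset K^\sigma_t$ and $K^\sigma_t\subset D_t$ persists if it holds at $t=t_0$.
\item If $t>0$ and $u(\cdot,t)\le\sigma$ on the boundary of a ball, then $u(\cdot,t)\le\sigma$ in the ball.
\end{enumerate}
\end{thm}

A ball of radius $r$ disappears after time $nr^2/2$. Also $\min u(\cdot,t)$ is nondecreasing in $t$, by comparison with constants. Hence
$$T(\sigma)=\max\{t:\ \min u(\cdot,t)\le\sigma\}$$
is positive, finite and nondecreasing on $[0,1]$. Since $T$ is differentiable almost everywhere, almost every $\sigma$ belongs to one of the sets
$$E_\Lambda=\{\sigma\in(0,1):\ |T(\sigma')-T(\sigma)|\le\Lambda|\sigma'-\sigma|\ \text{ for all }\sigma'\in[0,1]\},\qquad\Lambda\in\mathbb N.$$

\noindent{\em Notation.} The letters $c,C$ denote positive constants which may depend on $n$, $u_0$ and $\Lambda$, but not on $k$ or $\e$. We use freely the standard properties of level set equations \cite{CGG,BSS}. In particular, the characteristic function of a closed superlevel set of a subsolution is a subsolution, and the analogous statement holds for supersolutions.

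\begin{lem}\label{lem-speed}
\begin{enumerate}[(a)]
\item $\kappa_k$ is concave, homogeneous of degree one, orthogonally invariant and uniformly elliptic, and $\kappa_{k+1}(A)\le\kappa_k(A)\le\tr A$.
\item $\kappa_k\to\kappa$ locally uniformly on $\Gamma$, and $\kappa_k\to-\infty$ outside $\overline\Gamma$. On any compact subset of $\Gamma_+$ we have $\kappa_k=\kappa$ for large $k$.
\item Given $a,b>0$, the sets $\{A:\kappa_k(A)\ge a,\ A\le bI\}$ lie in a fixed compact subset of $\Gamma_+$ for large $k$.
\item If $e,\nu$ are orthonormal and $A\nu=0$, then $\kappa_k(A)\le A(e,e)+k^{-1}\tr A$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is clear, since $I\in\mathcal B$. For $A\in\Gamma$ and $s\ge0$ we have $\dot\kappa(A)+sI\in\mathcal B$ and $\tr(\dot\kappa(A)A)=\kappa(A)$. With Dini's theorem this gives the assertions in (b) about $\Gamma$ and $\Gamma_+$. If $A\notin\overline\Gamma$, choose $B_0$ with $\tr(B_0\,\cdot)\ge0$ on $\Gamma$ and $\tr(B_0A)<0$. Then $B_0\ge0$ and $I+sB_0\in\mathcal B$ for all $s>0$, so $\kappa_k(A)\to-\infty$.

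The sets in (c) are compact and decrease with $k$. Their intersection lies in $\overline\Gamma$. It misses $\partial\Gamma$, because there $\inf_k\kappa_k(A)\le\kappa(A+sI)\le CS_{n-1}(A+sI)^{1/(n-1)}\to0$ as $s\downarrow0$. So it is a compact subset of $\Gamma_+$, and (c) follows.

Finally, $B=e\otimes e+\nu\otimes\nu$ is the value of $\dot\kappa$ at $I-B\in\Gamma$. Using $B+k^{-1}I$ in the definition of $\kappa_k$ gives (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-weak}]
Planes are stationary, so $u_k=2$ outside $B_R$. Comparison with translates gives $|Du_k|\le\max|Du_0|$. The function $u_k(\lambda x,\lambda^2t)$ is the solution with initial value $u_0(\lambda x)$, so it differs from $u_k$ by at most $C|\lambda-1|$ for $\lambda$ near $1$. Hence $|\partial_tu_k|\le C/t$, and the convergence follows.

(i) Let $d$ be the signed distance to $\partial D_t$, positive outside. Near $\partial D_t$, the speed $\kappa$ of a level set of $d$ differs from $\partial_td$ by $O(|d|)$. Fix a large $N$ and a small $s>0$. The hypersurfaces $\{d=se^{Nt}\}$ move inward with speed less than $\kappa\le\kappa_k$. The hypersurfaces $\{d=-se^{Nt}\}$ move inward with speed greater than $\kappa_k$, once $k$ is large. Use them as barriers for $u_k$, and let $k\to\infty$ and then $s\to0$.

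(ii) The function $u$ is a subsolution of \eqref{eq-level} for every $k$. Suppose the claim fails at time $t_0$, and fix $y$ outside the closed ball. For small $\eta>0$ and large $N$, the function $u+\eta|x-y|^2-N(t-t_0)^2$ has a local maximum with $x$ in the open ball. The time derivative of the test function is then at most $\kappa_k(-2\eta\Pi)$ for every $k$. This contradicts Lemma \ref{lem-speed}(b).
\end{proof}

\subsection{The regularized flow}
Extend $u_0$ periodically, with any period greater than $4R$. For $\e>0$ consider the periodic problem
\begin{equation}\label{eq-reg}\tag{HMCF$_{k,\e}$}
\partial_tv=\kappa_k(Z),\qquad Z=J^{-1/2}D^2v\,J^{-1/2},\qquad J=I+\frac{Dv\otimes Dv}{\e^2},
\end{equation}
with $v(\cdot,0)=u_0$. Comparison with translates gives $|Dv|\le\max|Du_0|$. For fixed $k,\e$ the equation is therefore uniformly parabolic, and it is concave in $D^2v$. By the Evans--Krylov theory \cite[Chapter 6]{Kr} it has a global solution of parabolic class $C^{2,\alpha}$. As $\e\to0$ we have $J^{-1/2}\to\Pi$ for $Dv\ne0$. By the stability of viscosity solutions, as in \cite{ES}, $v$ converges locally uniformly to the periodic extension of $u_k$.

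Let $\cM_t\subset\R^{n+1}\times\R$ be the graph $z=v(x,t)/\e$, and let $\nu$ be the outer normal of its epigraph. We write $X=(x,z)$ and define on $\cM_t$
$$w=\e z=v,\qquad q=|Dv|^2+\e^2,\qquad P=q^{-1/2}=-\frac{\nu\cdot e_z}{\e},\qquad\zeta=\kappa_k(Z)=\partial_tv .$$
The second fundamental form of $\cM_t$, in a suitable orthonormal frame, is $A=PZ$. Thus $\cM_t$ moves with normal speed $\kappa_k(A)=P\zeta$.

For a fixed period we choose $\e=\e_k\to0$ so fast that the solutions, now called $v_k$, converge locally uniformly in $t>0$ to the periodic extension of $u$. Their graphs are denoted by $\cM^k_t$.

\section{The non-collapsing estimate}\label{sec-noncollapse}

In this section we show that the inscribed radius of a level set is bounded below by the size of the gradient. Put $C_1=\frac12\max\|D^2u_0\|$.

\begin{thm}\label{thm-nc}
\begin{enumerate}[(i)]
\item For $0\le\theta\le1$ and all $x_1,x_2,t$,
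\begin{equation}\label{eq-sqc}
u_k((1-\theta)x_1+\theta x_2,t)\ge\min_{i=1,2}u_k(x_i,t)-C_1\theta(1-\theta)|x_1-x_2|^2 .
\end{equation}
\item On $\cM^k_t$ we have $Z\le2C_1I$.
\item Let $\sigma\in(0,1)$ and $0<t\le T(\sigma)$. Then $|Du|^2\le C(T(\sigma)-t)$ almost everywhere on $K^\sigma_t$. Also, $\limsup q\le C(T(\sigma)-t)$ along any sequence of points of $\cM^k_{t_k}$ with $k\to\infty$, $t_k\to t$ and $w\to\sigma$.
\end{enumerate}
\end{thm}

Let $v$ solve \eqref{eq-reg} and put $U(X,t)=v(x,t)-\e z$. The level sets of $U$ are the vertical translates of $\cM_t$, so they all move with speed $\kappa_k$. Note that $|DU|=\sqrt q$.

\begin{prop}\label{prop-multi}
For every finite convex combination $Y=\sum\theta_iX_i$ in $\R^{n+2}$,
$$U(Y,t)\ge\min_iU(X_i,t)-C_1\sum\theta_i|X_i-Y|^2 .$$
\end{prop}

\begin{proof}
At $t=0$ this follows from Taylor's formula. If it fails later, then for some $\eta>0$ and $t_1$ the quantity
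$$\Psi=\min_iU(X_i,t)-U(Y,t)-C_1\sum\theta_i|X_i-Y|^2-\eta t$$
has a positive supremum over $t\le t_1$.

The supremum is attained. Indeed, Carath\'eodory's theorem, applied to the points $(X_i,|X_i|^2)$, lets us use at most $n+4$ points. By periodicity and vertical translation, $Y$ can be kept in a compact set. Since $U$ is Lipschitz, $\sum\theta_i|X_i-Y|^2$ is bounded where $\Psi>0$. So points whose weight tends to zero satisfy $\theta_i|X_i-Y|\to0$, and discarding them in the limit does not decrease $\Psi$.

At the maximum we have $t=t_0>0$, and we may assume that all $\theta_i>0$. At least two of the $X_i$ are distinct. Translate vertically so that $\min U(X_i,t_0)=0$, and then choose the origin so that $DU(Y,t_0)=2C_1Y$. Our configuration minimizes
$$g=\big[U(Y,t)-C_1|Y|^2\big]+C_1\sum\theta_i|X_i|^2+\eta t$$
among all convex combinations of points of $\{U(\cdot,t)\ge0\}$ with $t\le t_0$. The bracket is stationary in $Y$.

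Moving a small weight from $X_i$ to any $X\in\{U\ge0\}$ shows that $|X|\ge|X_i|$. Hence all $X_i$ have the same norm $r>0$, and the open ball $B_r(0)$ lies in $\{U<0\}$. So $X_i\in\cM_{t_0}$, the normal there is $X_i/r$, and the second fundamental form $A_i$ satisfies
$$N_i:=I-rA_i\ge0 .$$

Let $\rho=|Y|>0$, and let $A_Y$ be the second fundamental form of the level set through $Y$. Move each $X_i$ along $\cM_{t_0}$ with velocity $y_i\perp X_i$, and change $\theta_i$ at the rate $a_i$, where $\sum a_i=0$. Then $Y$ has velocity $y=\sum\theta_iy_i+\sum a_iX_i$. If $y\perp Y$, the second variation of $g$ gives
\begin{equation}\label{eq-second}
(\rho A_Y-I)(y,y)+\sum\theta_iN_i(y_i,y_i)\ge0 .
\end{equation}

Let $V$ be the span of the differences $X_i-X_j$, and $\pi$ the orthogonal projection onto $V^\perp$. Write $X_i=p+\xi_i$ and $Y=p+\xi$, with $p\perp V$ and $\xi_i,\xi\in V$. All $\xi_i$ have the same norm $a>0$, and $|\xi|\le a$. For $y\perp Y$ define
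$$R_iy=\pi y-a^{-2}(y\cdot p)\,\xi_i .$$
Then $R_iy\perp X_i$. Since $|y\cdot p|=|y\cdot\xi|\le a|y-\pi y|$, we have $|R_iy|\le|y|$. Also $y-\sum\theta_iR_iy\in V$, so \eqref{eq-second} applies with $y_i=R_iy$. Therefore
$$\rho A_Y\ge\sum\theta_i\,(I-R_i^TN_iR_i).$$
Since $N_i\ge0$ and $R_i$ is a contraction, the ordered eigenvalues of $R_i^TN_iR_i$ are at most those of $N_i$. By Lemma \ref{lem-speed}(a),
$$\kappa_k(\rho A_Y)\ge\sum\theta_i\,\kappa_k(I-N_i)=\sum\theta_i\,\kappa_k(rA_i).$$

Now let the $X_i$ follow the flow. At $t_0$ we get
$$\frac{dg}{dt}=2C_1\Big(\kappa_k(\rho A_Y)-\sum\theta_i\kappa_k(rA_i)\Big)+\eta>0,$$
which contradicts minimality over $t\le t_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-nc}]
For (i), restrict Proposition \ref{prop-multi} to $z=0$ and let $\e\to0$. The period is arbitrary, so the inequality holds for all $x_1,x_2$.

Next take two points with $U(X_2)\ge U(X_1)$, and let the weight of $X_2$ tend to zero. This gives
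$$DU(X_1)\cdot(X_2-X_1)\ge-C_1|X_2-X_1|^2 .$$
In other words, the epigraph contains a ball of radius $\sqrt q/(2C_1)$ tangent at $X_1$. Hence $A\le2C_1PI$, which is (ii). On the horizontal section through the center of this ball we have $v_k\le w+C\e$. Along a sequence as in (iii), it follows that $K^\sigma_t$ contains a ball of radius $\limsup\sqrt q/(2C_1)$.

In the same way, \eqref{eq-sqc} holds for $u$, and $K^\sigma_t$ contains a ball of radius $|Du(x,t)|/(2C_1)$ whenever $u(\cdot,t)$ is differentiable at $x\in K^\sigma_t$. A ball of radius $r$ in $K_t^\sigma$ forces $T(\sigma)-t\ge nr^2/2$. This proves (iii).
\end{proof}

\section{Connectedness and the diameter bound}\label{sec-conn}

We now exploit the fact that thin tubes do not pinch.

\begin{thm}\label{thm-conn}
\begin{enumerate}[(i)]
\item For $\sigma\in(0,1)$ and $t\ge0$, the sets $\Omega^\sigma_t$ and $K^\sigma_t$ are connected or empty.
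\item Let $\sigma\in E_\Lambda$, let $\tau>0$ be small, and put $t=T(\sigma)-\tau$. Then $\min\{u(\cdot,t),\sigma+3\tau\}$ has Lipschitz constant at most $C\sqrt\tau$, and
$$\diam K^{\sigma+\tau}_t\le C\sqrt\tau .$$
\end{enumerate}
\end{thm}

Our barriers are tubes around curves moving by curve shortening. To avoid singularities of the curves we lift them to {\em ramps}, as in \cite{AG}.

Let $\gamma_0:[0,\e]\to\R^{n+1}$ be smooth and constant near both ends. In this section $\e$ is a free small parameter. Extend the curve $z\mapsto(\gamma_0(z),z)$ by point reflections through its endpoints, and evolve the resulting periodic curve in $\R^{n+2}$ by curve shortening. Let $s$ be arclength and $\mathsf k$ the curvature. Then
$$(\partial_t-\partial_s^2)z_s=\mathsf k^2z_s,\qquad(\partial_t-\partial_s^2)\mathsf k\le\mathsf k^3 .$$
So $z_s$ stays positive, $\mathsf k\le\mathsf k/z_s$ stays bounded, and the solution exists for all time. By symmetry the two endpoints stay fixed. The arc $(\gamma,z)$ between them is the {\em ramp} starting from $\gamma_0$. It satisfies
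$$\gamma_t=\gamma_{ss},\qquad z_t=z_{ss},\qquad|\gamma_s|^2+z_s^2=1,\qquad0\le z\le\e .$$

\begin{lem}\label{lem-tube}
Let $Q$ be a smooth function on a ramp for $t_0\le t\le t_1$. Suppose that at every point either
\begin{equation}\label{eq-Q}
Q_{ss}-Q_t>4,\qquad\text{or}\qquad Q>0\ \text{ and }\ Q_{ss}-Q_t>2z_s^2+\frac{Q_s^2}{Q}.
\end{equation}
If the inclusion $\{x:|x-\gamma|^2\le Q\}\subset\Omega^\sigma_t$ holds at $t=t_0$ and at the two endpoints, then it holds at all points of the ramp.
\end{lem}

\begin{proof}
The closed space-time set $N=\{u\ge\sigma\}$ is the decreasing intersection of the sets $\{u_k\ge\sigma\}$. So its characteristic function is a subsolution of \eqref{eq-level} for every $k$. Suppose a smooth function $\phi$ is nonnegative on $N$ up to some time, and vanishes at a point of $N$ at that time. By Lemma \ref{lem-speed}(d), at that point
\begin{equation}\label{eq-test}
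\phi_t\le D^2\phi(e,e)\quad\text{for every unit vector }e\perp D\phi,\quad\text{provided }D\phi\ne0 .
\end{equation}
If $D\phi=0$, we still have $\phi_t\le\lambda_{\max}(D^2\phi)$.

Put $f(x,s,t)=|x-\gamma(s,t)|^2-Q(s,t)$. If the lemma fails, there is a first time at which $f$ vanishes at some $(x_0,s_0)$ with $x_0\notin\Omega_t^\sigma$. The point $s_0$ is interior. Parametrize the ramp by arclength at that time. Then
$$f_s=0,\qquad f_{ss}=2|\gamma_s|^2-2(x_0-\gamma)\cdot\gamma_{ss}-Q_{ss}\ge0,\qquad f_t=-2(x_0-\gamma)\cdot\gamma_{ss}-Q_t .$$
The test function $\phi=f(x,s_0,t)$ gives $f_t\le2$. Hence $Q_{ss}-Q_t=f_t-f_{ss}+2|\gamma_s|^2\le4$.

Suppose in addition that $Q>0$, and let $\nu=(x_0-\gamma)/\sqrt Q$. For a unit vector $e\perp\nu$, apply \eqref{eq-test} to $\phi=f(x,s_0+e\cdot(x-x_0),t)$. We obtain $f_t\le2-4\gamma_s\cdot e+f_{ss}$, that is,
$$Q_{ss}-Q_t\le2|e-\gamma_s|^2 .$$
Choose $e$ along the projection of $\gamma_s$ to $\nu^\perp$, and let $a\le1$ be the length of this projection. Then
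$$|e-\gamma_s|^2=(1-a)^2+(\gamma_s\cdot\nu)^2\le1-a^2+(\gamma_s\cdot\nu)^2=z_s^2+2(\gamma_s\cdot\nu)^2 .$$
From $f_s=0$ we have $(\gamma_s\cdot\nu)^2=Q_s^2/(4Q)$. Thus both alternatives in \eqref{eq-Q} fail.
\end{proof}

\begin{lem}\label{lem-join}
Suppose that $x_1,x_2\in\Omega^\sigma_t$ for all $t\in[t_0,t_1]$. If they lie in the same component of $\Omega^\sigma_{t_0}$, then they lie in the same component of $\Omega^\sigma_{t_1}$.
\end{lem}

\begin{proof}
Join the points by a curve in $\Omega^\sigma_{t_0}$ and consider its ramp, with $\e=r/4$. Let
$$Q=r^2-\frac{r^2(t-t_0)}{2(t_1-t_0)}+2z^2 .$$
Then $Q_{ss}-Q_t>4z_s^2$ and $Q_s^2/Q\le32\e^2z_s^2/r^2=2z_s^2$. The set $\{u<\sigma\}$ is open, so Lemma \ref{lem-tube} applies when $r$ is small. At time $t_1$ the curve $\gamma$ joins $x_1$ to $x_2$ in $\Omega^\sigma_{t_1}$.
\end{proof}

\begin{lem}\label{lem-long}
Suppose that $\Omega^\sigma_{t_0}$ contains the closed $2\ell$-neighborhood of a smooth curve whose endpoints are at distance $2L\ell$, where $L>1$. Then $T(\sigma)-t_0\ge(L-1)\ell^2/10$.
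\end{lem}

\begin{proof}
By scaling and a rigid motion, we may assume that $\ell=1$, that $t_0=0$, and that the first coordinate $\gamma^1$ equals $\pm L$ at the endpoints. On the ramp put
$$Q=1+2z^2-W,\qquad W=2e^{10t-L}\cosh\gamma^1 .$$
For small $\e$ we have $Q\le4$ everywhere and $Q<0$ at the endpoints. Moreover $Q_{ss}-Q_t\ge9W+4z_s^2$.

Where $W\ge1/2$, the first alternative in \eqref{eq-Q} holds. Where $W\le1/2$, we have $Q\ge1/2$ and
$$Q_s^2/Q\le4W^2+64\e^2z_s^2\le2W+2z_s^2,$$
so the second alternative holds. The ramp always has a point with $\gamma^1=0$, and $Q>0$ there as long as $10t\le L-1$. By Lemma \ref{lem-tube}, $\Omega^\sigma_t$ is nonempty for such $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-conn}]
(i) Let $O=\{u_k<\sigma\}\subset\R^{n+1}\times[0,\infty)$. Call a point of $O$ {\em accessible} if it can be joined within $O$ to time $0$ by finitely many moves of two kinds: along a curve at a fixed time, or backward in time at a fixed position. Since $O$ is open, the accessible points form an open set. An inaccessible point has $t>0$, and all nearby points at the same or earlier times are inaccessible too.

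Suppose there is an inaccessible point, at time $t_1$ say. For small $\eta>0$, the function $u_k+\eta t$ attains its minimum over the inaccessible points with $t\le t_1$. This is a minimum over a full backward neighborhood, which is impossible for a supersolution of \eqref{eq-level}. So every point of $O$ is accessible.

Any two points of $\Omega^\sigma_t$ lie in $\{u_k<\sigma\}\subset\{u<\sigma\}$ for some $k$. Take chains of moves from both of them to the connected set $\Omega^\sigma_0$, and subdivide time so that the chains use the same intervals. Applying Lemma \ref{lem-join} on each interval in turn, we see that the two points lie in one component. Thus $\Omega^\sigma_t$ is connected. So is $K^\sigma_t$, which is the nested intersection of the compact connected sets $\overline{\Omega^{\sigma'}_t}$, $\sigma'>\sigma$.

(ii) We have $T(\sigma+3\tau)-t\le(1+3\Lambda)\tau$. So the Lipschitz bound follows from Theorem \ref{thm-nc}(iii). Consequently $\Omega^{\sigma+3\tau}_t$ contains the closed $2\ell$-neighborhood of $\Omega^{\sigma+2\tau}_t$, with $\ell=c\sqrt\tau$. By (i), any two points of $K^{\sigma+\tau}_t$ are joined by a curve in $\Omega^{\sigma+2\tau}_t$. Lemma \ref{lem-long} bounds their distance by $C\sqrt\tau$.
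\end{proof}

\section{Passing to the limit at the extinction time}\label{sec-limit}

Throughout this section we fix $\sigma\in E_\Lambda$ and write $T=T(\sigma)$. We will show that shortly before $T$ the level set nearly contains a round sphere.

\begin{thm}\label{thm-sphere}
For small $\tau>0$ there are balls $B_\tau$, with radii in $[c\sqrt\tau,C\sqrt\tau]$, such that
$$\max_{\partial B_\tau}|u(\cdot,T-\tau)-\sigma|=o(\tau)\qquad\text{as }\tau\to0 .$$
The constants $c,C$ are the same for all $\sigma\in E_\Lambda$.
\end{thm}

\subsection{Evolution equations}
We work on the graphs $\cM^k_t$. Since $\zeta\le\tr Z$ and $Z\le2C_1I$, the function $\zeta$ is bounded above, and $|Z|\le C_2$ wherever $\zeta\ge0$. Choose $C_3>\max_{|Z|\le C_2}|Z+C_2I|^2$ and define the continuous function
$$\Theta=\zeta+\frac{1}{4\Lambda C_3}\min\{|Z+C_2I|^2,\,C_3\}.$$
Then $\zeta\le\Theta\le\zeta+\frac1{4\Lambda}$.

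Let $\mathcal P$ be the open region where $\zeta>\frac1{4\Lambda}$. It contains $\{\Theta>\frac1{2\Lambda}\}$. By Lemma \ref{lem-speed}, for large $k$ the tensor $Z$ stays on $\mathcal P$ in a fixed compact subset of $\Gamma_+$, near which $\kappa_k=\kappa$. So the flow is smooth on $\mathcal P$, and $cI\le\dot\kappa\le CI$ there. With $\partial_t$ the normal time derivative, we set
$$\cL=\partial_t-\dot\kappa^{ij}\nabla_i\nabla_j-2\dot\kappa^{ij}\,\nabla_i\log P\,\nabla_j .$$

\begin{lem}\label{lem-evol}
For large $k$, the following hold on $\mathcal P$:
\begin{gather*}
|\nabla P|\le CP|\nabla Z|,\qquad|\cL Z|\le C|\nabla Z|^2,\qquad\cL\Theta\le-c|\nabla Z|^2,\\
\cL q\le-c_1,\qquad|\nabla w|\le\e,\qquad|\cL w|\le C\e|\nabla Z| ,
\end{gather*}
where $c_1>0$ is independent of $k$.
\end{lem}

\begin{proof}
Since $A=PZ$, the Codazzi equations give
$$Z_{jl}\nabla_i\log P-Z_{il}\nabla_j\log P=\nabla_jZ_{il}-\nabla_iZ_{jl}.$$
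Diagonalize $Z$ and take $l=j\ne i$. At least $n\ge2$ eigenvalues of $Z$ are bounded below by $c$, so the first estimate follows.

Let $L=\dot\kappa^{ij}\nabla_i\nabla_j$ and $\mathcal V=\dot\kappa^{ij}(A^2)_{ij}$. The computations in \cite{An1} give
\begin{equation}\label{eq-evol}
\begin{gathered}
(\partial_t-L)X=0,\qquad(\partial_t-L)\nu=\mathcal V\nu,\qquad(\partial_t-L)\kappa=\mathcal V\kappa,\\
(\partial_t-L)A^i_j=\mathcal VA^i_j+\ddot\kappa(\nabla^iA,\nabla_jA).
\end{gathered}
\end{equation}
In particular $(\partial_t-L)P=\mathcal VP$, so that $\cL(f/P)=P^{-1}(\partial_t-L-\mathcal V)f$. Hence
$$\cL\zeta=0,\qquad\cL Z^i_j=P^{-1}\ddot\kappa(\nabla^iA,\nabla_jA).$$
The last tensor is nonpositive by concavity. It is $O(|\nabla Z|^2)$ because $|\ddot\kappa|\le C/P$ and $|\nabla A|\le CP|\nabla Z|$. Since $Z+C_2I\ge0$, we get
$$\cL|Z+C_2I|^2\le-2\dot\kappa^{ij}\langle\nabla_iZ,\nabla_jZ\rangle,$$
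which gives the estimate for $\Theta$. Next,
$$\cL P^{-2}=-2\mathcal VP^{-2}-2P^{-4}\dot\kappa(\nabla P,\nabla P)\le-2\dot\kappa^{ij}(Z^2)_{ij}\le-c_1 .$$
Finally, $w=\e z$ and $\cL w=-2\dot\kappa(\nabla\log P,\nabla w)$.
\end{proof}

\subsection{Choice of the base points}
Let $\Theta_*$ be the largest limit of $\Theta$ along sequences of points of $\cM^k_{t}$ with $k\to\infty$, $t\to T$ and $w\to\sigma$.

\begin{lem}\label{lem-positive}
We have $\Theta_*\ge1/\Lambda$.
\end{lem}

\begin{proof}
Let $m(t)=\min u(\cdot,t)$ and $m_k(t)=\min v_k(\cdot,t)$. Then $m(T)=\sigma$. For small $s>0$ we have $T(m(T+s))\ge T+s$, and hence $m(T+s)-\sigma\ge s/\Lambda$.

The functions $m_k$ are nondecreasing and Lipschitz, and they converge to $m$. For almost every $t$, the derivative $m_k'(t)$ equals $\zeta$ at a minimum point of $v_k(\cdot,t)$. So there are minimum points with $t\in[T,T+s]$ at which $\Theta\ge\zeta\ge1/\Lambda-o(1)$. Let $k\to\infty$ and then $s\to0$.
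\end{proof}

\begin{lem}\label{lem-base}
For each small $\tau>0$ there are points of $\cM^k_{T-\tau}$, along a subsequence $k\to\infty$, at which
$$w\to\sigma,\qquad c\tau\le q\le C\tau,\qquad\liminf\Theta\ge\Theta_*-C\delta(\tau),$$
where $\delta(\tau)\to0$ as $\tau\to0$.
\end{lem}

\begin{proof}
Let $\omega(\tau)$ be the supremum of $\limsup(\Theta-\Theta_*)_+$ over sequences of points at time $T-\tau$ with $k\to\infty$ and $w\to\sigma$. By the definition of $\Theta_*$, we have $\omega(\tau)\to0$. Put $\delta=\sqrt{\omega(\tau)}+\tau$.

Take points at times $t_k\to T$, with heights $w_k\to\sigma$, at which $\Theta\to\Theta_*$. For $T-\tau\le t\le t_k$ consider
$$\Phi=\Theta+\frac\delta\tau\big(q+c_1(t-t_k)\big)-\frac{(w-w_k)^2}{\e}-\sqrt\e\,(t-t_k).$$
Its maximum is at least $\Theta_*-o(1)$. Since $\Theta$ and $q$ are bounded above, $|w-w_k|\le C_\tau\sqrt\e$ at a maximum point. There $q\le C\tau+o(1)$ by Theorem \ref{thm-nc}(iii). Hence $\Theta\ge\Theta_*-C\delta-o(1)$, and the point lies in $\mathcal P$ if $\tau$ is small. By Lemma \ref{lem-evol}, for large $k$,
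$$\cL\Phi\le-c|\nabla Z|^2+C_\tau\sqrt\e\,|\nabla Z|+C\e-\sqrt\e<0 .$$
So the maximum occurs at $t=T-\tau$, and there
$$\Theta+\delta q/\tau\ge\Theta_*+c_1\delta-o(1).$$
Since $\Theta\le\Theta_*+\delta^2+o(1)$ at these points, we conclude that $q\ge c_1\tau/2$.
\end{proof}

\subsection{The proof of Theorem \ref{thm-sphere}}
It is enough to find the balls along a subsequence of any given sequence $\tau_i\to0$. By Lemma \ref{lem-base} we can choose $k_i\to\infty$ and points $X_i\in\cM^{k_i}_{T-\tau_i}$ at which
$$\Theta\to\Theta_*,\qquad c\tau_i\le q\le C\tau_i,\qquad w=\sigma+o(\tau_i).$$
We take $k_i$ so large that also $\e_{k_i}=o(\tau_i)$ and $|v_{k_i}-u|=o(\tau_i)$ near time $T$.

Translate $(X_i,T-\tau_i)$ to the origin and dilate parabolically by the factor $\tau_i^{-1/2}$. Replace $P$ by $\sqrt{\tau_i}P$, so that the relation $A=PZ$ is kept. Then \eqref{eq-evol} and the first three estimates of Lemma \ref{lem-evol} are unchanged. At the origin, $c\le P\le C$. On bounded sets of the rescaled space-time,
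\begin{equation}\label{eq-upper}
w=\sigma+o(\tau_i),\qquad\Theta\le\Theta_*+o(1).
\end{equation}

View $Z$ as a symmetric operator on $\R^{n+2}$ with $Z\nu=0$. To each point of the rescaled flows we attach its {\em state} $Y=(X,\nu,Z,P)$, an element of a fixed Euclidean space. Pass to a subsequence along which the sets of triples $(Y,t,\Theta)$, $t\le0$, converge in the sense of Kuratowski. Let $\cS$ be the closed set of all $(Y,t)$ such that $(Y,t,\Theta_*)$ belongs to the limit. It contains a point with $X=0$, $t=0$ and $c\le P\le C$. Two further properties will be used.
\begin{enumerate}[(a)]
\item On $\cS$ the vector $\nu$ is horizontal. Indeed $\nu\cdot e_z=-\e_{k_i}P/\sqrt{\tau_i}$ on the rescaled flows.
\item The $x$-projection of $\cS\cap\{t=0\}$ is bounded. Indeed, its points are limits of rescaled points $x_i$ with
\begin{equation}\label{eq-onlevel}
u(x_i,T-\tau_i)=\sigma+o(\tau_i),
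\end{equation}
by \eqref{eq-upper} and the Lipschitz bound in time. So Theorem \ref{thm-conn}(ii) applies.
\end{enumerate}

For $a\in\R^{n+2}$ put $a^\top=a-(a\cdot\nu)\nu$, and define a polynomial vector field on the space of states by
$$\mathcal E_a(Y)=\big(a^\top,\ PZa^\top,\ -P(Z^2a^\top\otimes\nu+\nu\otimes Z^2a^\top),\ 0\big).$$
This is the derivative that the state would have in the direction $a^\top$ if $\nabla Z$ and $\nabla P$ vanished. By \eqref{eq-evol} and Lemma \ref{lem-evol}, at points of $\mathcal P$ with bounded state, and for unit tangent vectors $e$,
\begin{equation}\label{eq-state}
D_eY=\mathcal E_e(Y)+O(|\nabla Z|),\qquad|\cL Y|\le C(1+|\nabla Z|^2).
\end{equation}
Here $\cL$ acts on each Euclidean component of $Y$. Passing from covariant to Euclidean derivatives of $Z$ only adds terms of size $O(1+|\nabla Z|)$.

\begin{claim}\label{claim-tangent}
Let $\phi(Y,t)$ be smooth. If $\phi|_{\cS}$ has a local maximum at $(Y_0,t_0)$, then $\mathcal E_a\phi=0$ there for every $a$.
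\end{claim}

\begin{proof}
Assume $\phi(Y_0,t_0)=0$. Fix $b>0$ and put
$$\psi=\phi+b\phi^2-|Y-Y_0|^4-(t-t_0)^2 .$$
On a small closed ball $\mathcal N$ around $(Y_0,t_0)$, the function $\psi|_\cS$ has a strict maximum at the center. Choose points of the rescaled flows at which $(Y,t,\Theta)\to(Y_0,t_0,\Theta_*)$. By \eqref{eq-upper} we can let $N_i\to\infty$ so slowly that $N_i(\Theta-\Theta_*)\to0$ at these points and $N_i\sup(\Theta-\Theta_*)_+\to0$, the supremum being taken over points with $(Y,t)\in\mathcal N$.

Maximize $\psi(Y,t)+N_i\Theta$ over the points of the $i$-th flow with $(Y,t)\in\mathcal N$ and $t\le0$. At the maximum points $\Theta\to\Theta_*$. So their limits lie in $\cS$, and hence $(Y,t)\to(Y_0,t_0)$. For large $i$ they lie in $\mathcal P$, and there
$$0\le\cL(\psi+N_i\Theta)\le\psi_t+D_Y\psi\cdot\cL Y-\dot\kappa^{jl}D_Y^2\psi(D_jY,D_lY)-cN_i|\nabla Z|^2 .$$
By \eqref{eq-state} the right side is at most $C_b(1+|\nabla Z|^2)-cN_i|\nabla Z|^2$. Hence $\nabla Z\to0$ at these points. Dropping the last term and letting $i\to\infty$, we get
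$$0\le C_\phi-c\,b\sum_j(\mathcal E_{e_j}\phi)^2\qquad\text{at }(Y_0,t_0).$$
Here $e_j$ is an orthonormal basis of $\nu_0^\perp$, and $C_\phi$ does not depend on $b$. Let $b\to\infty$.
\end{proof}

We now recall Bony's theorem \cite[Th\'eor\`eme 2.1]{Bo}. Let a closed subset of Euclidean space be given, and a locally Lipschitz vector field. Suppose that whenever an open ball misses the set and its boundary touches the set, the field is tangent to that boundary at the touching point. Then every integral curve which meets the set stays in it.

Apply Claim \ref{claim-tangent} with $\phi$ equal to minus the squared distance to the center of such a ball. It follows that $\cS_0=\cS\cap\{t=0\}$ is invariant under $\mathcal E_{a(Y)}$, for every smooth function $a(Y)$.

Take $(X,\nu,Z,P)\in\cS_0$, and a unit eigenvector $e\perp\nu$ of $PZ$ with eigenvalue $\lambda\ne0$. Let $\mathsf R$ be the skew map with $\mathsf R\nu=e$ and $\mathsf Re=-\nu$ which vanishes on the orthogonal complement of these two vectors. For the field obtained by applying $\mathsf R$ to the current normal, the integral curve rotates the state rigidly, in the plane of $e$ and $\nu$, about the point $X-\nu/\lambda$. So all these rotations stay in $\cS_0$. In particular the half turn
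$$(X,\nu,Z,P)\mapsto(X-2\nu/\lambda,\,-\nu,\,Z,\,P)$$
stays in $\cS_0$.

If $\lambda'$ is another nonzero eigenvalue, two half turns translate $X$ by $2(1/\lambda'-1/\lambda)\nu$ and leave $\nu,Z,P$ unchanged. This can be repeated indefinitely. By (a) and (b) we must have $\lambda'=\lambda$. A quarter turn takes $\nu$ to $e$, so $e$ is horizontal by (a).

Now start from the point of $\cS_0$ with $X=0$ and $c\le P\le C$. The operator $PZ$ has at least $n$ positive eigenvalues. We have shown that they all equal one number $\lambda$, and that their eigenvectors are horizontal. So the eigenspace is the whole $n$-dimensional space of horizontal vectors orthogonal to $\nu$, and $\lambda=nP\kappa(Z)\in[c,C]$. Rotating in all these directions, we find that the $x$-projection of $\cS_0$ contains a full sphere of radius $1/\lambda$.

Every point of this sphere is a limit of rescaled points satisfying \eqref{eq-onlevel}. By the Lipschitz bound of Theorem \ref{thm-conn}(ii), $u(\cdot,T-\tau_i)=\sigma+o(\tau_i)$ uniformly on the corresponding unscaled spheres. \qed

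\section{Convexity before extinction}\label{sec-convex}

Theorem \ref{thm-sphere} does not exclude further pieces of the level set, joined to the sphere by thin necks. In this section we rule them out and complete the proof of Theorem \ref{thm-main}.

\subsection{Trapping between spheres}

\begin{prop}\label{prop-trap}
For almost every $\sigma_0\in E_\Lambda$ the following holds. Given a small $\delta>0$, for all small $\tau>0$ there are closed balls $B_-\subset B_+$, with radii $\rho_\pm$, such that
$$B_-\subset K^\sigma_{T(\sigma_0)-\tau}\subset B_+\quad\text{for }|\sigma-\sigma_0|\le\delta\tau,\qquad\Big|\frac n2\rho_\pm^2-\tau\Big|\le3\Lambda\delta\tau .$$
\end{prop}

\begin{proof}
Let $E_{\eta,m}$ be the set of $\sigma\in E_\Lambda$ for which the error in Theorem \ref{thm-sphere} can be made at most $\eta\tau$, for all $\tau\le1/m$. These sets are measurable, and for each $\eta>0$ they exhaust $E_\Lambda$. So almost every $\sigma_0\in E_\Lambda$ is, for every rational $\eta>0$, a density point of some $E_{\eta,m}$. Fix such a $\sigma_0$.

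Let $N$ be a large integer, depending only on $n$, $u_0$ and $\Lambda$, and take $\eta<\delta/(10N)$. Put $t=T(\sigma_0)-\tau$. For small $\tau$ we can pick $N$ levels of $E_{\eta,m}$ in $[\sigma_0+\delta\tau,\sigma_0+2\delta\tau]$, mutually at least $\delta\tau/(2N)$ apart. Each such level $\sigma$ has $\tau/2\le T(\sigma)-t\le2\tau$. So there is a sphere of radius at least $c\sqrt\tau$ on which $|u(\cdot,t)-\sigma|\le2\eta\tau$.

These $N$ spheres are disjoint, since $u$ takes different values on them. They all lie in $K_t^{\sigma_0+\tau}$, which has diameter at most $C\sqrt\tau$. For $N$ large, two of the balls must therefore meet, and so one of them, $B'$, lies inside the other, $B''$. Let $\sigma',\sigma''$ be their levels.

By Theorem \ref{thm-weak}(ii), $u\le\sigma''+2\eta\tau$ in $B''$, so $\sigma'<\sigma''$. The set $\Omega_t^{\sigma''-2\eta\tau}$ is connected, contains $\partial B'$, and misses $\partial B''$. Hence it lies in $B''$. With $B_+=B''$ we obtain
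$$K_t^{\sigma_0+\delta\tau}\subset B_+\subset K_t^{\sigma_0+3\delta\tau}.$$
The same argument on $[\sigma_0-3\delta\tau,\sigma_0-2\delta\tau]$ gives a ball with $K_t^{\sigma_0-3\delta\tau}\subset B_-\subset K_t^{\sigma_0-\delta\tau}$. Finally, Theorem \ref{thm-weak}(i) gives
$$T(\sigma_0-3\delta\tau)\le t+\frac n2\rho_-^2\le t+\frac n2\rho_+^2\le T(\sigma_0+3\delta\tau),$$
and the bound on the radii follows.
\end{proof}

\subsection{Improvement of the trapping}
Fix $\sigma_0$, $\delta$ and $\tau$ as in Proposition \ref{prop-trap}, and let $x_0$ be the center of $B_+$. We replace $u$ by
$$\rho_+^{-2}\big(u(x_0+\rho_+x,\ T(\sigma_0)-\tau+\rho_+^2t)-\sigma_0\big),$$
and likewise for $u_k$. The level $\sigma_0$ becomes $0$ and $B_+$ becomes the unit ball. The inequality \eqref{eq-sqc} and the bound $|T(\sigma)-T(0)|\le\Lambda|\sigma|$ keep their constants.

The support function $h$ of a uniformly convex solution satisfies, on $S^n$,
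\begin{equation}\label{eq-support}
\partial_th=-\frac1{\Delta h+nh}.
\end{equation}
The unit ball gives $h=R(t)=\sqrt{1-2t/n}$. The difference $f$ of two solutions $h,\tilde h$ satisfies
\begin{equation}\label{eq-diff}
\partial_tf=\frac{\Delta f+nf}{(\Delta h+nh)(\Delta\tilde h+n\tilde h)} .
\end{equation}
By \eqref{eq-support}, the integral $\int h(\Delta h+nh)$ decreases at the constant rate $2|S^n|$. Since the solution shrinks to a point \cite{An1}, its remaining lifetime is
\begin{equation}\label{eq-life}
\frac1{2|S^n|}\int_{S^n}h\,(\Delta h+nh).
\end{equation}

A {\em $\delta$-trap on $[t_0,\frac12]$} is a pair of uniformly convex solutions $D^\pm_t$, with support functions $h^\pm$, such that on this time interval
$$D^-_t\subset K^\sigma_t\subset D^+_t\quad\text{for }|\sigma|\le\delta,\qquad h^+-h^-\le\delta^{3/4}.$$
Its {\em size} is $\sup_{t,\pm}\|h^\pm(t)-R(t)\|_{C^{2,1/2}(S^n)}$.

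\begin{lem}\label{lem-improve}
There are $\beta,s_0,\delta_0>0$ with the following property. Suppose there is a $\delta$-trap on $[t_0,\frac12]$ of size $s\le s_0$, where $0\le t_0\le\frac14$ and $\delta\le\delta_0$. Then there is a $\delta^{5/4}$-trap on $[t_0+3\delta^\beta,\frac12]$ of size at most $s+\delta^{1/10}$.
\end{lem}

We will use the following theorem of Wang \cite[Theorem 1.1]{Wa}. Let $F(M,p,y,t)$ be nondecreasing in the matrix $M$, with $F(0,0,y,t)=0$. Suppose that on $\{|M|+|p|\le a\}$ it is uniformly elliptic and bounded in $C^2$. Then there is $\mu>0$, depending only on these bounds, with the following property. Every viscosity solution of $f_t=F(D^2f,Df,y,t)$ in $B_1\times(-1,0]$ with $|f|\le\mu$ is bounded in $C^{2,1/2}(B_{1/2}\times(-\frac14,0])$, and satisfies $|D^2f|+|Df|\le a$ there.

\begin{proof}[Proof of Lemma \ref{lem-improve}]
Put
$$b=\delta^{3/4},\qquad\delta'=\delta^{5/4},\qquad r^2=\delta^\beta,\qquad t'=t_0+2r^2 ,$$
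where $\beta$ is small. The point of the argument is that $b^2\ll\delta'\ll\delta$. Fix levels $\sigma$ and $\sigma'=\sigma+\delta'$ in $[-3\delta',3\delta']$. Take $k$ so large that $|u_k-u|\le\delta'/2$ for $0\le t\le\frac12$, and that $\kappa_k=\kappa$ near the curvatures of $\partial D^+_t$. Then
$$D_t^-\subset\{u_k<\sigma\},\qquad\{u_k\le\sigma'\}\subset D_t^+ .$$

\smallskip
\noindent{\em Step 1. Graphical solutions between two levels.}
Choose coordinates $(y,z)\in\R^n\times\R$ centered at a point of $\partial D^+_{t'}$, with $z$ in the outer normal direction. Let $\mathcal Q=\overline B_r\times[t'-r^2,t']$. Over a neighborhood of $\mathcal Q$, the hypersurface $\partial D_t^+$ is a graph $z=g_0(y,t)$. The Schauder estimates for \eqref{eq-support} give $|D^mg_0|\le C_mr^{2-m}$ for $m\ge2$. With $z$ restricted to $|z|\le\frac1{10}$, define
$$f^+(y,t)=\max\{z:u_k(y,z,t)\le\sigma\},\qquad f^-(y,t)=\min\{z:u_k(y,z,t)\ge\sigma'\}.$$
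Both functions lie between $g_0-2b$ and $g_0$. The function $f^+$ is an upper semicontinuous subsolution, and $f^-$ is a lower semicontinuous supersolution, of
\begin{equation}\label{eq-graph}
g_t=-\kappa_k\big(-\mathsf g^{-1/2}D^2g\,\mathsf g^{-1/2}\big),\qquad\mathsf g=I+Dg\otimes Dg .
\end{equation}

We claim that $f^+<f^-$. Otherwise $(y,f^+)$ lies on the segment from $(y,f^-)$ to $(y,g_0)$, which has length at most $2b$. At both ends $u_k\ge\sigma'$. Then \eqref{eq-sqc} gives $u_k(y,f^+,t)\ge\sigma'-C_1b^2>\sigma$, a contradiction.

Hence there is a smooth $\psi$ with $f^+<\psi<f^-$ on $\mathcal Q$. Equation \eqref{eq-graph} is continuous, degenerate parabolic and independent of $y$. So it has a comparison principle on $\mathcal Q$ \cite[Theorem 8.2]{CIL}. For $N$ large, depending on $k$ and $\psi$, the functions
$$\psi\pm N(r^2-|y|^2),\qquad\psi\pm N(t-t'+r^2)$$
are supersolutions for the plus sign and subsolutions for the minus sign. For the first pair this follows from $\tr\mathsf g^{-1}\ge n-1$, $\kappa_k\le\tr$, and $\kappa_k(A)\ge k^{-1}\tr A$ for $A\ge0$. Perron's method now gives a continuous solution $g$ which equals $\psi$ on the parabolic boundary. By comparison,
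$$f^+\le g\le f^-\qquad\text{on }\mathcal Q .$$

The function $r^{-2}(g-g_0)(ry,t'+r^2t)$ is bounded by $2b/r^2$, which is small. It solves an equation to which Wang's theorem applies. The constants do not depend on $k$ or $\delta$, since $\kappa_k=\kappa$ near the curvatures of $g_0$. By that theorem and the Schauder estimates, $g(\cdot,t')$ is smooth on $B_{r/4}$, with
$$|Dg|\le Cr,\qquad|D^mg|\le C_mr^{2-m}\quad(m\ge2).$$

\smallskip
\noindent{\em Step 2. A convex body between two levels.}
Write each graph $g(\cdot,t')$ from Step 1 as a radial graph $|x|=\varrho$ over a cap of $S^n$ of radius $cr$. On each ray through the cap, $u_k(\cdot,t')>\sigma$ where $|x|>\varrho$, and $u_k(\cdot,t')<\sigma'$ where $|x|<\varrho$. This property is preserved by convex combinations of the functions $\varrho$. Gluing with a partition of unity at scale $r$, we obtain a smooth domain $D$ with
$$K_{t'}^{\sigma-\delta'}\subset D\subset K_{t'}^{\sigma'+\delta'} .$$

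The radial functions of $D$ and $D^+_{t'}$ differ by at most $Cb$, and both have $C^4$ norm at most $Cr^{-4}$. By interpolation they differ by at most $Cb^{1/4}r^{-3}$ in $C^3$. So $D$ is uniformly convex. The two support functions also differ by at most $Cb$, and their $C^4$ norms are bounded by a fixed power of $1/r$. Interpolating again, and taking $\beta$ small, we find that they differ by at most $\delta^{1/8}$ in $C^3$.

Apply this with $\sigma=2\delta'$ and with $\sigma=-3\delta'$. We get smooth uniformly convex bodies $\tilde D^\pm$ with
\begin{equation}\label{eq-chain}
K_{t'}^{-4\delta'}\subset\tilde D^-\subset K_{t'}^{-\delta'}\subset K_{t'}^{\delta'}\subset\tilde D^+\subset K_{t'}^{4\delta'} .
\end{equation}

\smallskip
\noindent{\em Step 3. The new gap.}
Evolve $\tilde D^\pm$ from time $t'$, and let $\tilde h^\pm$ be the support functions. If $s_0$ is small, the Schauder estimates for \eqref{eq-diff} and a continuity argument give
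$$\|\tilde h^\pm(t)-h^+(t)\|_{C^{2,1/2}}\le C\delta^{1/8}\le\delta^{1/10},\qquad t'\le t\le\tfrac12 .$$
By Theorem \ref{thm-weak}(i), the inclusions \eqref{eq-chain} persist. So the extinction times of $\tilde D^\pm$ differ by at most $T(4\delta')-T(-4\delta')\le8\Lambda\delta'$. For $f=\tilde h^+-\tilde h^-\ge0$, formula \eqref{eq-life} then gives
$$c\int_{S^n}f\le\int_{S^n}f\,(\Delta+n)(\tilde h^++\tilde h^-)\le C\delta',\qquad t'\le t\le\tfrac12 .$$
Since $f$ solves the uniformly parabolic equation \eqref{eq-diff}, the local maximum principle \cite[Chapter VII]{Li} yields $f\le Cr^{-n}\delta'$ for $t\ge t'+r^2$. For small $\beta$ and $\delta_0$ this is at most $(\delta')^{3/4}$. Thus $\tilde D^\pm_t$ is the required trap.
\end{proof}

\subsection{The proof of Theorem \ref{thm-main}}
Part (i) is Theorem \ref{thm-conn}(i). For (ii), almost every level belongs to some $E_\Lambda$ and satisfies Proposition \ref{prop-trap}. Fix such a level, take $\delta$ small, and normalize as above.

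The flows of $B_\pm$ form a $\delta_1$-trap on $[0,\frac12]$, with $\delta_1=\delta/2$ and size at most $C\delta$. Put $\delta_{j+1}=\delta_j^{5/4}$. The constants in Lemma \ref{lem-improve} do not depend on $\delta$ or $\tau$. So we may assume that $\delta$ was chosen so small that
$$\delta_1\le\delta_0,\qquad3\sum_j\delta_j^\beta\le\frac14,\qquad C\delta+\sum_j\delta_j^{1/10}\le s_0 .$$
By induction, for every $j$ there is a $\delta_j$-trap on $[\frac14,\frac12]$ of size at most $s_0$.

Let $j\to\infty$. For $\frac14\le t\le\frac12$ the set $K^0_t$ is then a convex body, whose support function is a limit of solutions of \eqref{eq-support} lying within $s_0$ of $R(t)$ in $C^{2,1/2}$. Hence $\partial K^0_t$ is a uniformly convex solution, smooth for $t>\frac14$. By Theorem \ref{thm-weak}(i), the weak flow coincides from then on with the classical solution. By the theorem of Andrews \cite{An1}, this solution shrinks to a round point. \qed

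\end{document}
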